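\documentclass[aps,pre,onecolumn,showpacs]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\po}{{\rm po}}

\begin{document}
\title{Error bounds to all orders in $\hbar$ for the periodic orbit
quantization of chaotic maps by harmonic inversion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For nonlinear hyperbolic maps of the torus with an analytic, strictly convex
action, the frequencies of the periodic orbit signal with $n$ corrections in
$\hbar$ are proved to reproduce the whole quantum spectrum. The root mean
square error is $O(\hbar^{n+1})$ and the largest error is $O(\hbar^{n+1/2})$,
while the mean level spacing is of order $\hbar$. No separation of the levels
is assumed, and orbits up to a fixed multiple of the Heisenberg time suffice.
For the weakly perturbed cat map the first correction is both necessary and
sufficient for the error to vanish in units of the level spacing.
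\end{abstract}

\pacs{03.65.Sq, 05.45.Mt}
\maketitle

Gutzwiller's trace formula \cite{Gut90} relates the levels of a chaotic system
to its periodic orbits. Apart from special cases, such as linear maps of the
torus \cite{Kea91}, it is the first term of an expansion in $\hbar$, and the
following terms can be calculated orbit by orbit \cite{Gas93,Vat96}. Its
error for two degrees of freedom, or for an area preserving map, is
traditionally estimated to be comparable to the mean level spacing
\cite{Pri98}. This estimate does not follow from the accuracy of the
individual terms. Levels are resolved at the Heisenberg time, which is of
order $1/\hbar$, and by then the absolute errors of the orbits add up to an
exponentially large number.

Harmonic inversion extracts levels from the divergent orbit sum \cite{Mai97}.
Main, Weibert, and Wunner \cite{Mai98} extended it to the $\hbar$ expansion
and obtained large gains in accuracy for the circle billiard. They later
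treated the open three-disk system \cite{Wei02} and, at leading order, the
baker's map \cite{Wei01}. In their scheme the response function is linearized
in the level shifts, which presupposes separated levels. The gain in accuracy
is observed numerically, and there is no bound on the error.

Rigorous results do not yet reach the level spacing. Faure \cite{Fau07} proved
the trace formula with corrections for nonlinear Anosov maps up to any fixed
multiple of the time $|\ln\hbar|$, and pointed to the Heisenberg time as a
major goal. A recent result for flows also holds for logarithmic times
\cite{Moy26}. The closest work is that of Faure and Tsujii \cite{Fau15}. They
showed that the leading order orbit sum of an Anosov map equals, up to a
decaying remainder, the trace of the powers of a matrix defined by the
classical dynamics. This matrix agrees with a conventional quantization up to
an error that vanishes with $\hbar$ but is not controlled on the scale of the
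level spacing. A related comparison with the wave operator, to leading orders,
has just been obtained for geodesic flows \cite{Fau26}.

In this paper we prove, for a class of nonlinear chaotic maps, that the orbit
sum with $n$ corrections determines every eigenvalue of the given quantum map
to within $O(\hbar^{n+1/2})$, with root mean square error $O(\hbar^{n+1})$.
The precise statement is Eqs.~(\ref{main1}) and (\ref{main2}). To our
knowledge this is the first proof that periodic orbits give the levels of such
a system more accurately than their mean spacing. The idea is to write the
semiclassical propagator as the exact quantum evolution plus a memory term,
and to show that this term is weak and short ranged even after summation over
all paths.

We consider the maps $f(q_0,q_1)=(q_1,W'(q_1)-q_0)$ mod 1 with
\begin{equation}
 W(q)=\tfrac12aq^2+v(q)\;,\qquad W''(q)>2\quad\mbox{for all real }q\;,
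\label{W}
\end{equation}
where $a$ is an integer and $v$ is real analytic with period 1. These maps are
uniformly hyperbolic, and $v$ need not be small. For $\hbar=1/(2\pi N)$ with
$aN$ even, the quantum map is the unitary $N\times N$ matrix
\begin{equation}
 U_{jk}=(iN)^{-1/2}e^{i[W(x_j)-x_jx_k]/\hbar}\;,\qquad x_j=j/N\;.
\label{U}
\end{equation}
Its eigenvalues $u_k$ have mean spacing $2\pi/N$, and the Heisenberg time is
$N$.

A fixed point of $f^t$ lifts to a real sequence $q_i$ with integers
$m=q_t-q_0$ and $m'=q_{t-1}-q_{-1}$. Its action is
$S_\po=\sum_{i=0}^{t-1}[W(q_i)-q_iq_{i+1}]+m'q_0$. A change of the lift or of
the starting point changes $NS_\po$ by an integer. The Hessian $H_\po$ of the
action is the cyclic matrix with diagonal $W''(q_i)$ and couplings $-1$, and
$\det H_\po=|\det(M_\po-1)|$, with $M_\po$ the monodromy matrix \cite{Mac83}.
The periodic orbit signal of order $n$ is
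\begin{equation}
 Z_t=\sum_{{\rm Fix}\,f^t}{\cal A}_\po e^{iS_\po/\hbar}\;,\qquad
 \ln{\cal A}_\po=L_\po=-\tfrac12\ln\det H_\po+\sum_{j=1}^n\hbar^jc_j\;.
\label{Z}
\end{equation}
The $c_j$ are the usual stationary phase coefficients, i.e., sums of connected
diagrams with $j+1$ loops, vertices $v^{(k)}(q_i)$ with $k\ge3$, and lines
$g=H_\po^{-1}$. For example,
\begin{equation}
 c_1=-\frac i8\sum_jv^{(4)}(q_j)g_{jj}^2
 +i\sum_{j,k}v'''(q_j)v'''(q_k)
 \Big(\frac{g_{jj}g_{jk}g_{kk}}8+\frac{g_{jk}^3}{12}\Big)\;.
\label{c1}
\end{equation}
Expanding the exponential would give additive amplitudes as in
Ref.~\cite{Mai98}. We keep the corrections in the exponent because they grow
in proportion to $t$. Below, $n$ is fixed and $N$ is large. The letters $C$ and
$c$ denote positive constants that are independent of $N$, of $t$, and of the
orbit, and $X\asymp Y$ means $cY\le X\le CY$.

We begin with open paths on the real line and their complex neighbors. Choose
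$\mu>1$ with $b=\mu+1/\mu<\min W''$, and $\delta>0$ such that $v$ is
holomorphic and ${\rm Re}\,W''\ge b$ for $|{\rm Im}\,q|\le2\delta$. Let
$\Omega$ be the strip $|{\rm Im}\,q|\le\delta$. A path of length $t$ solves
\begin{equation}
 W'(q_i)=q_{i-1}+q_{i+1}\quad(0<i<t)\;,\qquad q_0=x\;,\quad q_t=y\;.
\label{path}
\end{equation}
The inverse of $W'$ maps the strip $|{\rm Im}\,q|\le b\delta$ into $\Omega$
with derivative at most $1/b$. Hence Eq.~(\ref{path}) is a contraction in the
maximum norm, and for $x,y\in\Omega$ it has a unique solution in $\Omega$,
holomorphic in $x$ and $y$. Its interior points satisfy
$|{\rm Im}\,q_i|\le2\delta/b$, and no point moves farther than the end points
do. The semiclassical propagator is
\begin{equation}
 G_t(x,y)=(2\pi i\hbar)^{-1/2}e^{iS_t/\hbar+L_t}\;,\qquad
 L_t=-\tfrac12\ln D_t+\sum_{j=1}^n\hbar^jc_j\;.
\label{G}
\end{equation}
Here $S_t=\sum_{i=0}^{t-1}[W(q_i)-q_iq_{i+1}]$, while $D_t=\det H$ and the
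$c_j$ are formed with the Hessian $H$ of the $t-1$ interior points. The kernel
$G_1$ is the exact propagator on the line, and $G_t$ is the stationary phase
approximation to $G_1^t$. We let $G_0$ be the identity.

All estimates will be weighted with the instability of the path. Let $J_{ik}$
be the determinant of the tridiagonal matrix with diagonal
$|W''(q_i)|,\dots,|W''(q_k)|$ and couplings $-1$. By the three-term recursion,
adding a site multiplies it by a factor between $\mu$ and $C$. Joining two
adjacent intervals gives the product of their determinants times a factor
between $1-\mu^{-2}$ and 1. Thus, for $i\le j\le k$,
\begin{equation}
 J_{ik}\ge\mu^{k-i}\;,\qquad J_{ik}\asymp J_{ij}J_{jk}\;,
\label{J}
\end{equation}
and $J_{0t}\asymp D_t$ on real paths. Displacing the points by $\Delta q_j$
changes $\ln J_{ik}$ by at most $C\sum_j|\Delta q_j|$. The element
$(H^{-1})_{ik}$ is a sum over nearest neighbor walks from $i$ to $k$, with a
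factor $1/W''$ for each visit to a site. By Cramer's rule the moduli of these
terms add up to at most $C/J_{ik}$. In particular
\begin{equation}
 |\partial_xq_k|\le C/J_{0k}\;,\qquad|\partial_yq_k|\le C/J_{kt}\;.
\label{response}
\end{equation}

Now expand every line of every diagram into walks, and expand $\ln D_t$ into
$\sum_i\ln W''(q_i)$ and closed walks. Each term visits an interval of sites.
Collecting the terms that visit the same interval gives
\begin{equation}
 L_t=\sum_{0<i\le k<t}\ell_r(q_i,\dots,q_k)\;,\qquad
 |\ell_r|\le Cr^c/J_{ik}\;,\qquad r=k-i+1\;,
\label{local}
\end{equation}
with periodic functions $\ell_r$ that do not depend on $t$. To obtain the
bound, mark a visit to $i$ and a visit to $k$ and cut the walks there. This
leaves a connected graph with a bounded number of vertices. A chain of lines
from $i$ to $k$ contributes at most $C/J_{ik}$, every other line contributes
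at most $C$, and the vertex positions contribute a power of $r$. The bound
holds for each coefficient of $\hbar$ and, by Cauchy's estimate, for the first
two derivatives of $\ell_r$.

Two consequences will be needed. First,
\begin{equation}
 |\partial_xL_t|+|\partial_yL_t|\le C\;,\qquad
 |\partial_x\partial_yS_t|+|\partial_x\partial_yL_t|\le Ct^c/J_{0t}\;.
\label{mixed}
\end{equation}
Indeed $\partial_x\partial_yS_t=-\partial_yq_1$. In $\partial_x\partial_yL_t$
the intervals belonging to $\partial_xq_j$, $\ell_r$, and $\partial_yq_{j'}$
together cover $[0,t]$. The same holds for the three factors in
$\partial_x\partial_yq_k
=-\sum_j(H^{-1})_{kj}W'''(q_j)\,\partial_xq_j\,\partial_yq_j$.
Second, for a periodic orbit, with $J_\po=J_{0t}$,
\begin{equation}
 L_\po=\sum_{i=1}^t\sum_{r<t}\ell_r(q_i,\dots,q_{i+r-1})+O(t^c/J_\po)\;.
\label{Lpo}
\end{equation}
Terms that miss a site of the cycle are the same as on the line. A term that
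visits every site becomes a tree when its loops are opened. The tree lifts to
an interval of at least $t$ sites, and is bounded as in Eq.~(\ref{local}). We
fix exponents $1/2<\beta<\beta'<1$, so that $t^c/J_{0t}\le CJ_{0t}^{-\beta'}$.

Next we compose two propagators. Adding to a path an integer solution of
$k_{i+1}+k_{i-1}=ak_i$ gives another path. We call $\alpha(x,y)$ a symbol if it
is invariant under these shifts, bounded and continuous on
$\Omega\times\Omega$, and holomorphic in the interior. The kernels
$\alpha G_t$ are oscillatory integral operators with bounded amplitude and
nondegenerate phase. They act continuously on Schwartz functions and on
tempered distributions \cite{Asa78}, so their products are associative. We
have $(\alpha G_s)(\alpha'G_t)=(\alpha*\alpha')G_{s+t}$ with
\begin{equation}
 (\alpha*\alpha')(x,y)=\int\alpha(x,q)\,\alpha'(q,y)\,w(q)\,dq\;,\qquad
 w=(2\pi i\hbar)^{-1/2}e^{i\varphi/\hbar+B}\;,
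\label{star}
\end{equation}
where $\varphi=S_s(x,q)+S_t(q,y)-S_{s+t}(x,y)$ and $B$ is the same combination
of the $L$'s. The stationary point $q_*$ is the point $q_s$ of the path from
$x$ to $y$. Since $\varphi'=W'(q)-q_{s-1}-q_{s+1}$, where $q_{s\pm1}$ are the
neighbors of $q$ on the two pieces, the properties above give
\begin{equation}
\begin{split}
 &\varphi(q_*)=\varphi'(q_*)=0\;,\qquad{\rm Re}\,\varphi''\ge b-2\;,\qquad
  |\varphi''|\le C\;,\qquad|B|\le C(1+|q-q_*|)\quad\mbox{in }\Omega\;,\\
 &\pm{\rm Im}\,\varphi'\ge(b-2)\delta\quad\mbox{on }{\rm Im}\,q=\pm\delta\;.
\end{split}
\label{cond}
\end{equation}
We integrate from $-\infty$ along the lower edge of $\Omega$, cross the strip
through $q_*$ at $45^\circ$, and continue along the upper edge. On this
contour ${\rm Im}\,\varphi\ge c\min(|q-q_*|^2,|q-q_*|)$. Hence
$\alpha*\alpha'$ is again a symbol, on the same strip.

Write $E=Ce^{C|q-q_*|}$ for a factor that absorbs powers of $|q-q_*|$ and the
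change of any $J$ when $q_*$ is replaced by $q$. Then
\begin{equation}
 \int|q-q_*|^jE\,|w\,dq|\le C\hbar^{j/2}\;,\qquad
 \Big|\int w\,dq-1\Big|\le C\hbar^{n+1}\;.
\label{one}
\end{equation}
For the second bound, note that a stationary phase series may be computed by
integrating over the variables in any order. The expansion of $\int w\,dq$
therefore equals 1 through order $\hbar^n$, for real paths and by analyticity
for complex ones. Its remainder is uniform because it is that of a single
Laplace integral satisfying (\ref{cond}).

Suppose that $w$ and $\tilde w$ both satisfy (\ref{cond}) and (\ref{one}) with
the same $q_*$, and that
\begin{equation}
 |\varphi-\tilde\varphi|\le\eta|q-q_*|^2E\;,\qquad|B-\tilde B|\le\eta E\;,
\label{close}
\end{equation}
the latter for each coefficient of $\hbar$. Then
\begin{equation}
 \int|q-q_*|^jE\,|(w-\tilde w)\,dq|\le C\eta\hbar^{j/2}\;,\qquad
 \Big|\int(w-\tilde w)\,dq\Big|\le C\eta\hbar^{n+1}\;.
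\label{two}
\end{equation}
To see this, interpolate $(\varphi,B)$ linearly, which preserves (\ref{cond}),
and write
$w-\tilde w=\int_0^1[i(\varphi-\tilde\varphi)/\hbar+B-\tilde B]\,w_\tau\,d\tau$.
The first bound is immediate. Laplace's method gives the second integral as a
polynomial in $\hbar$ of degree at most $n$, plus a remainder bounded by
$C\eta\hbar^{n+1}$. The polynomial vanishes because of (\ref{one}). If $h$ is
holomorphic with $|h|\le E$, Cauchy's estimate gives
$|h(q)-h(q_*)|\le|q-q_*|E$, and so
\begin{equation}
 \Big|\int hw\,dq-h(q_*)\Big|\le C\hbar^{1/2}\;,\qquad
 \Big|\int h\,(w-\tilde w)\,dq\Big|\le C\eta\hbar^{1/2}\;.
\label{three}
\end{equation}

The basic case of (\ref{close}) is the removal of the last step of the path,
i.e., the replacement of $(t,y)$ by $(t-1,y')$ with $y'=q_{s+t-1}$ and $t\ge2$.
In this case
\begin{equation}
 \eta=CJ_{s,s+t}^{-\beta'}\;.
\label{trunc}
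\end{equation}
Let $y''$ be the penultimate point of the piece from $q$ to $y$. By
Eq.~(\ref{response}), $|y''-y'|\le|q-q_*|E/J_{s,s+t}$. This bounds both
$\varphi'-\tilde\varphi'$ and $L_{t-1}(q,y'')-L_{t-1}(q,y')$. The rest of
$B-\tilde B$ comes from the intervals $[i,s+t-1]$ in Eq.~(\ref{local}). Those
with $i\le s$ contribute at most $Ct^c/J_{s,s+t}$ in total. Each of the others
occurs twice with opposite signs, on the paths through $q$ and through $q_*$,
and the difference is at most $t^cE/(J_{si}J_{i,s+t})$. This proves
(\ref{trunc}). Removing the first step of the path is treated in the same way.

We can now introduce the memory. Define kernels $R_t=r_tG_t$ recursively by the
renewal equation
\begin{equation}
 G_t=\sum_{k=1}^tR_kG_{t-k}\;,\qquad\mbox{i.e.,}\qquad
 G(z)=\sum_{t\ge0}z^tG_t=[1-R(z)]^{-1}\;,\quad R(z)=\sum_{k\ge1}z^kR_k\;.
\label{renewal}
\end{equation}
Operator renewal equations are a familiar tool in ergodic theory \cite{Sar02}.
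Here $R_1=G_1$, and the $R_t$ with $t\ge2$ would vanish if $G_t$ were exact.
Let $p_{k,t}$ be the symbol of $R_kG_{t-k}$, so that $\sum_kp_{k,t}=1$ and
$p_{t,t}=r_t$. For a family of symbols put
$\nabla\alpha_t=\alpha_t(x,y)-\alpha_{t-1}(x,q_{t-1})$ and
$\|\alpha_t\|=\sup J_{0t}^\beta|\alpha_t|$. Subtracting the sum rules for $t$
and $t-1$ gives $r_t=-\sum_{k<t}\nabla p_{k,t}$ for $t\ge2$.
Eqs.~(\ref{one})--(\ref{trunc}) yield
\begin{equation}
 |\nabla p_{1,t}|\le C\hbar^{n+1}J_{1t}^{-\beta'}\;,\qquad
 |\nabla p_{k,t}|\le C\hbar^{1/2}\|r_k\|J_{0k}^{-\beta}J_{kt}^{-\beta'}
 \quad(2\le k<t)\;.
\label{p}
\end{equation}
For $k=t-1$ one uses the second bound of (\ref{one}) or the first of
(\ref{three}). Since $J_{0k}^{-\beta}J_{kt}^{-\beta'}\le
CJ_{0t}^{-\beta}\mu^{-(\beta'-\beta)(t-k)}$, we obtain
$\|r_t\|\le C\hbar^{n+1}+C\hbar^{1/2}\max_{2\le k<t}\|r_k\|$.

We also need $Q(z)=zR'(z)G(z)=\sum_tz^t\rho_tG_t$. Its symbols
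$\rho_t=\sum_kkp_{k,t}$ satisfy $\rho_1=1$ and
$\nabla\rho_t=-\sum_{k<t}(t-k)\nabla p_{k,t}$. For small $\hbar$, induction on
$t$ now gives
\begin{equation}
 \|r_t\|\le C\hbar^{n+1}\;,\qquad\|\nabla\rho_t\|\le C\hbar^{n+1}
 \qquad\mbox{for all }t\ge2\;.
\label{memory}
\end{equation}

We return to the torus. Under an integer shift of the path, a kernel
$K=\alpha G_t$ transforms as
\begin{equation}
 K(x+k_0,y+k_t)=e^{2\pi iN(k_{-1}x-k_{t-1}y)}K(x,y)\;.
\label{cov}
\end{equation}
Let $d_t=k_t$ for the solution with $k_0=0$ and $k_1=1$. Eq.~(\ref{cov}) and
Poisson summation show that $K$ preserves the space of 1-periodic combs of
delta functions at the points $x_j$, and acts on it by the matrix
\begin{equation}
 \hat K_{jk}=\frac1N\sum_{m=0}^{d_t-1}K(x_j,x_k+m)\;.
\label{hat}
\end{equation}
The map $K\mapsto\hat K$ is thus multiplicative, and $\hat R_1=U$.

For real paths $\partial_yq_1=1/D_t$, and $q_1$ increases by 1 when $y$
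increases by $d_t$. Since $\ln D_t$ has bounded derivatives,
$\sum_m1/D_t(x,y+m)\le C$, which is a form of the sum rule of
Ref.~\cite{Han84}. Fix $\theta_1$ and $\theta$ with
$\mu^{1/2-\beta}<\theta_1<\theta<1$. The corrections in $L_t$ are
$O(\hbar t)$, so
\begin{equation}
 \sum_m|e^{L_t}|J_{0t}^{-\beta}\le Ce^{C\hbar t}\sum_mD_t^{-1/2-\beta}
 \le C\theta_1^t\;.
\label{sum}
\end{equation}
This is where $\beta>1/2$ is needed: the decay of the memory outweighs the
proliferation of paths. Summing moduli in this way is related to the
hyperbolic dispersion estimate of Ref.~\cite{Ana07}. The entries of $\hat R_t$
are at most $CN^{-1/2}\hbar^{n+1}\theta_1^t$. In the Hilbert-Schmidt norm,
therefore,
\begin{equation}
 \|\hat R_t\|_2\le C\hbar^{n+1/2}\theta_1^t\qquad(t\ge2)\;.
\label{HS}
\end{equation}

It remains to connect the memory with the periodic orbits. Take the trace of
Eq.~(\ref{hat}), insert a smooth function whose integer translates sum to 1,
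and apply Poisson summation. This gives integrals of
$K(q,q+m)e^{im'q/\hbar}$ over $q$, with integer $m'$. By Eq.~(\ref{cov}),
integer shifts of the path permute these integrals, and the terms of each
class combine into one integral over the whole line. Its phase
$\Phi=S_t(q,q+m)+m'q$ is strictly convex. The stationary point is a fixed
point of $f^t$, and each fixed point occurs once. Hence
\begin{equation}
 \Tr\hat Q_t=\sum_{{\rm Fix}\,f^t}{\cal A}_\po e^{iS_\po/\hbar}\,I\;,\qquad
 I=\int\rho_t(q,q+m)\,w_\po(q)\,dq\;,
\label{trace}
\end{equation}
where $w_\po$ has $\varphi=\Phi-S_\po$ and $B=L_t(q,q+m)-L_\po$. It satisfies
(\ref{cond}) and (\ref{one}) for the same reasons as before. We claim that the
average of $I$ along every orbit is
\begin{equation}
 \frac1t\sum_{i=0}^{t-1}I\big(f^i(q_0,q_1)\big)
 =1+O(\hbar^{n+1}J_\po^{-\beta})\;.
\label{average}
\end{equation}

To prove this, unroll the orbit on the line. Let $w_{s,s'}$ be the weight in
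(\ref{star}) for the path from $q_{-s}$ to $q_{s'}$, cut at $q_*=q_0$, with
$s,s'\ge t$. By repeated use of (\ref{trunc}), $w_{s,s'}$ and $w_{t,t}$ satisfy
(\ref{two}) with $\eta=CJ_\po^{-\beta'}$. The same is true of $w_{t,t}$ and
$w_\po$. Indeed, an integer shift takes the piece from $q_{-t}$ to $q$ into the
piece from $q_0$ to $q+m$. The difference of the two phases is then
\[
 S_t(q,q+m)-S_t(q_0,q+m)-S_t(q,q_t)+S_t(q_0,q_t)\;,
\]
which is bounded by Eq.~(\ref{mixed}). The difference of the two $B$'s is the
same combination of $L_t$, plus $L_{2t}(q_{-t},q_t)-L_t(q_0,q_t)-L_\po$. This
last expression is $O(t^c/J_\po)$ by Eqs.~(\ref{local}) and (\ref{Lpo}).

We must also compare the amplitudes $\rho_{s'}(q,q_{s'})$ and $\rho_t(q,q+m)$.
Each equals $1+\sum_{j\ge2}\nabla\rho_j$, evaluated on the initial segments of
its own path, and so each is $1+O(\hbar^{n+1})$. The $t$th points of the two
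paths differ by at most $2|q-q_*|$. For $j<t$ their $j$th points therefore
differ by at most $E/J_{jt}$. By (\ref{memory}) and Cauchy's estimate, the
amplitudes differ by at most
\[
 \hbar^{n+1}E\Big(\sum_{j<t}J_{0j}^{-\beta}J_{jt}^{-1}
 +\sum_{j\ge t}J_{0j}^{-\beta}\Big)\le C\hbar^{n+1}J_\po^{-\beta}E\;.
\]
Together with (\ref{one}) and (\ref{two}) this shows that
\begin{equation}
 \int\rho_{s'}(q,q_{s'})\,w_{s,s'}(q)\,dq=I+O(\hbar^{n+1}J_\po^{-\beta})\;.
\label{unroll}
\end{equation}
Now use the exact identity $zG'(z)=G(z)Q(z)$. For symbols it reads
$T=\sum_{s=0}^{T-1}1*\rho_{T-s}$, where the factor 1 has length $s$. Evaluate
it on $T$ steps of the unrolled orbit. All terms are bounded, and
Eq.~(\ref{unroll}) applies to all but at most $2t$ of them. Dividing by $T$ and
letting $T\to\infty$ proves (\ref{average}).

Each fixed point has a lift with $0\le q_0<1$ and $0\le m<d_t$. Since
$|\Phi''|\le C$, only a bounded number of values $m'$ occur for each $m$.
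Moreover $\det H_\po=D_t\Phi''\asymp D_t(0,m)$. Eq.~(\ref{sum}) therefore also
bounds $\sum|{\cal A}_\po|J_\po^{-\beta}$, and Eqs.~(\ref{trace}) and
(\ref{average}) give
\begin{equation}
 |Z_t-\Tr\hat Q_t|\le C\hbar^{n+1}\theta_1^t\;.
\label{ZQ}
\end{equation}

Finally we eliminate the memory. By (\ref{HS}), the equation
\begin{equation}
 \tilde U=U+\sum_{k\ge2}\hat R_k\tilde U^{1-k}
\label{Utilde}
\end{equation}
is a contraction on a ball $\|\tilde U-U\|_2\le C\hbar^{n+1/2}$, and so has a
solution there. Comparison of coefficients shows that
\[
 1-\hat R(z)=P(z)(1-z\tilde U)\;,\qquad
 P(z)=1+\sum_{j\ge1}z^j\sum_{k>j}\hat R_k\tilde U^{j-k}\;.
\]
For $|z|\le1/\theta$, both $P-1$ and $P'$ have Hilbert-Schmidt norm
$O(\hbar^{n+1/2})$. Thus $\Tr(zP'P^{-1})$ is holomorphic there and is
$O(\hbar^n)$. The logarithmic derivative of the determinant gives
$\Tr\hat Q(z)=\sum_{t\ge1}z^t\Tr\tilde U^t-\Tr(zP'P^{-1})$. Let $z_k$ be the
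eigenvalues of $\tilde U$. Cauchy's estimate and (\ref{ZQ}) yield
\begin{equation}
 \boxed{\;\Big|Z_t-\sum_{k=1}^Nz_k^t\Big|\le C\hbar^n\theta^t
 \qquad\mbox{for all }t\ge1\;.\;}
\label{main1}
\end{equation}

To compare the $z_k$ with the $u_k$ we adapt an argument of Kahan for Hermitian
matrices \cite{Kah75}. Choose an orthonormal basis in which $\tilde U$ is upper
triangular, and let $\Lambda$ be its diagonal part. On and below the diagonal,
$U-\Lambda$ coincides with $U-\tilde U$. The part of $U$ above the diagonal is
the adjoint of the part of $U^{-1}-\tilde U^{-1}$ below it. Hence
$\|U-\Lambda\|_2\le C\|U-\tilde U\|_2$. The Hoffman-Wielandt theorem
\cite{Hof53} states that the eigenvalues of two normal matrices can be paired
so that their squared differences sum to at most the squared Hilbert-Schmidt
distance. With this pairing,
\begin{equation}
 \boxed{\;\sum_{k=1}^N|z_k-u_k|^2\le C\hbar^{2n+1}\;.\;}
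\label{main2}
\end{equation}

Eqs.~(\ref{main1}) and (\ref{main2}) constitute our main result. They hold for
every $W$ satisfying (\ref{W}), every $n\ge0$, and all sufficiently large $N$
with $aN$ even. The constants $C$ and $\theta<1$ depend only on $W$ and $n$.
The first equation, whose leading order form is due to Faure and Tsujii
\cite{Fau15}, justifies the ansatz of harmonic inversion. The signal consists
of exactly $N$ exponentials of unit weight on a decaying background, and it
determines the $z_k$ uniquely. The second equation identifies them with the
quantum eigenvalues, including multiplicities. In units of the mean spacing,
the root mean square error is $O(N^{-n})$ and the largest error is
$O(N^{1/2-n})$, however close the levels may be.

The trace formula itself follows for long times. Since
$|\Tr(\tilde U^t-U^t)|\le tN^{1/2}\|\tilde U-U\|_2(1+C\hbar^{n+1/2})^t$,
\begin{equation}
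 |Z_t-\Tr U^t|\le Ct\hbar^n\qquad\mbox{for }1\le t\le\hbar^{-n-1/2}\;.
\label{long}
\end{equation}
With two corrections the error thus tends to zero at the Heisenberg time, and
further corrections reach any power of $1/\hbar$.

Only a finite signal is required. Because the weights are known, the inversion
can be carried out with Newton's identities, as in a cycle expansion
\cite{Cvi89}. Put $e_0=1$ and $je_j=-\sum_{t=1}^jZ_te_{j-t}$, and fix
$1<\varrho<\varrho_1<1/\theta$. Then for $T\ge CN$ the polynomial
$\sum_{j\le T}e_jz^j$ has exactly $N$ zeros in $|z|<\varrho$, and their
reciprocals satisfy (\ref{main2}).

To prove this, note that by (\ref{main1}) the full series equals
$\prod_k(1-zz_k)$ times a factor bounded above and below on $|z|\le\varrho_1$.
Its tail on $|z|\le\varrho$ is therefore at most
$e^{CN}(\varrho/\varrho_1)^T$. For a lower bound let
$s=\lfloor\ln N/(2\ln a)\rfloor$. There are fewer than $a^t$ fixed points of
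$f^t$, so Eq.~(\ref{long}) gives $|\Tr U^t|\le Ca^t$ for $t\le s$. Summing the
Fej\'er kernel of order $s$ over the eigenphases shows that an arc of length
$1/s$ contains at most $CN/s$ of them. The same holds for the phases of the
$z_k$. If $|z|\le\varrho$ and $z$ is at least $\hbar^{n+2}$ away from all the
$1/z_k$, it follows that
\[
 \sum_k\ln|1-zz_k|\ge-\frac{CN}s\Big(\ln\hbar^{-n-2}
 +\sum_{j=1}^s\ln\frac{Cs}j\Big)\ge-CN\;.
\]
Rouch\'e's theorem now applies on $|z|=\varrho$, and on the boundary of each
connected component of the union of the disks of radius $\hbar^{n+2}$ about the
$1/z_k$. These components have diameter at most $2N\hbar^{n+2}=O(\hbar^{n+1})$,
which proves the assertion.

The order of the error is set by the first omitted correction. Let
$\ell_r^{(j)}$ be the part of $c_j$ that visits a given interval of $r$ sites,
and let $\gamma_j=\sum_r\int\ell_r^{(j)}dq_0\,dq_1$ be the phase space average
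of $c_j$ per step. Then
\begin{equation}
 \prod_kz_k/u_k=\exp\big\{-N\hbar^{n+1}[\gamma_{n+1}+o(1)]\big\}\;.
\label{det}
\end{equation}
Indeed, Eqs.~(\ref{HS}) and (\ref{Utilde}) give
$\ln\det(\tilde UU^{-1})=\sum_{k\ge2}\Tr(\hat R_kU^{-k})+O(\hbar^{2n+1})$. The
$k$th term is at most $CN\hbar^{n+1}\theta_1^k$, so the limit may be taken for
fixed $k$. To first order in the difference $\delta G$ between $G(z)$ and the
exact series, $R(z)=zG_1+(1-zG_1)\,\delta G\,(1-zG_1)$. The resulting second
difference of $c_{n+1}$ selects a single interval, so that
$r_k=-\hbar^{n+1}[\ell_{k-1}^{(n+1)}+o(1)]$. Insert Eq.~(\ref{hat}) for both
factors in $N^{-1}\Tr(\hat R_kU^{-k})$. Pairs of equal paths give a Riemann sum
for $\int r_k\,dq_0\,dq_1$. For distinct paths, the $x$ derivative of the
action difference is a difference of values of $q_1$ that stays away from the
integers. These terms drop out after summation by parts, and (\ref{det})
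follows. For $n\ge1$ the root mean square error is thus exactly of order
$\hbar^{n+1}$ whenever $\gamma_{n+1}\ne0$.

As an example we take the perturbed cat map \cite{Bas95,Boa95},
\begin{equation}
 W(q)=2q^2+\frac\kappa{4\pi^2}\sin2\pi q\;.
\end{equation}
Condition (\ref{W}) holds for all $|\kappa|<2$. With the single correction
(\ref{c1}), every eigenvalue is obtained to within $O(N^{-1/2})$ mean spacings,
and the root mean square error is $O(N^{-1})$ mean spacings.

This correction cannot be omitted. For $\kappa=0$ we have
$g_{jj}=g_0=12^{-1/2}$, and the positions at two different times are
independent and uniformly distributed. Each single position remains uniformly
distributed for $\kappa\ne0$, so that $\langle v^{(4)}\rangle=0$. To first
order in $\kappa$, $g_{jj}=g_0-\sum_kg_{jk}^2v''(q_k)$. At order $\kappa^2$ only
the terms with $k=j$ survive in the average of Eq.~(\ref{c1}). Using
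$\langle v^{(4)}v''\rangle=-\langle v'''^{\,2}\rangle=-2\pi^2\kappa^2$, we find
\begin{equation}
 \gamma_1=ig_0^3\Big(-\frac14+\frac18+\frac1{12}\Big)2\pi^2\kappa^2+o(\kappa^2)
 =-\frac{i\pi^2\kappa^2}{288\sqrt3}+o(\kappa^2)\;.
\end{equation}
Apply Eq.~(\ref{det}) with $n=0$ and small $\kappa\ne0$. As $N\to\infty$, the
mean error of the uncorrected Gutzwiller eigenvalues is at least
$|\gamma_1|/4\pi^2=\kappa^2/(1152\sqrt3)+o(\kappa^2)$ mean spacings. By
Eq.~(\ref{main2}) it is also bounded above by a constant number of spacings.
The traditional estimate \cite{Pri98} is therefore exact in order for this
system.

The proof uses neither a Markov partition nor a weak nonlinearity. It does use
the analyticity of $W$ and the absence of caustics implied by (\ref{W}), and it
does not cover flows or billiards. The constants have not been evaluated, and
the number of orbits still grows exponentially with the length of the signal.

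In summary, the $\hbar$ expansion of the periodic orbit signal has been shown
to determine the complete spectrum of a class of nonlinear chaotic maps to any
algebraic accuracy. Each additional correction gains one power of $\hbar$,
degenerate levels need no separate treatment, and the required periods remain
proportional to the Heisenberg time at every order.

\end{document}
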